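\documentclass[11pt]{article}
\usepackage{times,amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\textup{P}}
\newcommand{\ga}{\gamma}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\err}{\mathrm{err}}

\begin{document}
\title{Noisy sorting without resampling in optimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An unknown order on $n$ items is observed through one noisy comparison per
pair, each correct with probability at least $1/2+\ga$. Braverman and Mossel
showed that an order contradicting the fewest comparisons can be found with
high probability in time $n^{O(\ga^{-4})}$. We find such an order in time
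$O(\ga^{-2}n\log n)+2^{\mathrm{poly}(1/\ga)}n$. The first term is optimal in
both $n$ and $\ga$. For every fixed $\ga>0$ the time is $O(n\log n)$, a bound
previously known only for approximate sorting with error probability below
$1/4$.

A second algorithm takes time $n\,2^{O(\ga^{-2}+\ga^{-1}\sqrt{\log n})}$, which
is polynomial for $\ga=\Omega(1/\sqrt{\log n})$. This range cannot be extended
unless the feedback arc set problem on uniformly random tournaments can be
solved in subexponential time.
\end{abstract}

\section{Introduction}

This paper concerns sorting with comparisons that are unreliable and cannot be
repeated. A round-robin league is the usual example. Every two teams meet once,
the stronger team is only somewhat more likely to win, and one wants a final
table with as few upsets as possible.

For arbitrary match results, finding this table is NP-hard. Braverman and
Mossel~\cite{BM08} discovered that it takes polynomial time when the results are
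a noisy version of a linear order, with a degree that grows with the noise. We
show that at every fixed noise level it is, up to a constant factor, as easy as
ordinary sorting.

\subsection{The Sorting Model}

There are $n\ge2$ items with an unknown \emph{true order} $<$. A query on a pair
returns $q(x,y)=-q(y,x)\in\{\pm1\}$, where $q(x,y)=1$ reports that $x$ is the
larger item. We set $q(x,x)=0$.

\begin{definition}\label{def:model}
Let $0<\ga\le1/2$. The answers have \emph{bias} $\ga$ if there are independent
signs $Z_{xy}=Z_{yx}$, one for each pair, such that $\P[Z_{xy}=1]=1/2+\ga$ and
$q(y,x)\ge Z_{xy}$ whenever $x<y$.
\end{definition}

By a standard coupling this includes the model of~\cite{BM08}, in which the
answers are independent and each is correct with probability at least $1/2+\ga$.
It also allows an adversary to inspect all the errors and correct any of them.
The algorithm knows $\ga$, and its coins are independent of $q$ and $Z$. Bias
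$\ga$ implies every smaller bias, so we may take $\ga$ to be a power of $1/2$.

\begin{definition}
An \emph{order} of a set $S$ of $m$ items is a bijection
$\si:S\to[m]=\{1,\dots,m\}$. It is \emph{optimal} if it maximizes the score
\[
s_q(\si)=\sum_{x,y\in S:\ \si(y)<\si(x)}q(x,y).
\]
\emph{Noisy sorting without resampling (NSWR)} is the problem of finding an
optimal order of all $n$ items.
\end{definition}

The optimal orders are those with the fewest upsets. When all error
probabilities are equal and positive, they are the maximum likelihood orders. We
write $\pi$ for the true order of whichever set is under discussion. The
\emph{dislocation} of $x$ in $\si$ is $|\si(x)-\pi(x)|$.

\subsection{Related Sorting Models and Results}

Without assumptions on $q$, maximizing the score is the feedback arc set problem
for tournaments, which is NP-hard~\cite{ACN,Alon}. Instances with an order that
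has $k$ upsets can be solved in time $2^{O(\sqrt k)}n^{O(1)}$
\cite{Feige,KS,FP}. In our setting, however, $k$ is typically of order $n^2$.

Braverman and Mossel~\cite{BM08} solve NSWR in time $n^{O((\be+1)\ga^{-4})}$ with
failure probability $n^{-\be}$, using $O_\ga(n\log n)$ queries. They also prove
that optimal orders have total dislocation $O_\ga(n)$ and maximum dislocation
$O(\ga^{-4}\log n)$. Their later paper~\cite{BM09} reports the exponent
$O(\ga^{-3-\varepsilon})$ for the running time. Rubinstein and Vardi~\cite{RV}
obtain polynomial time for $\ga=\Omega((\log\log n/\log n)^{1/6})$; see also the
account in~\cite{KSY}.

Faster algorithms are known if one asks only for small dislocation. Klein,
Penninger, Sohler and Woodruff~\cite{KPSW} achieve maximum dislocation
$O(\log n)$ in time $O(n^2)$ for error probability at most $1/20$. Geissmann,
Leucci, Liu and Penna~\cite{GLLP} achieve maximum dislocation $O(\log n)$ and
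total dislocation $O(n)$ in time $O(n\log n)$. They need a common error
probability below $1/4$, or a bound below $1/11$ if the error probabilities are
otherwise unrestricted. They pose as an open problem whether this time is
attainable for every constant error probability below $1/2$. Statistical rates
for small $\ga$ are studied in~\cite{MWR,KSY}. If queries may be repeated with
fresh noise, the true order itself can be found with $O_\ga(n\log n)$
queries~\cite{FRPU,GX}.

\subsection{Main Results}

Fix $\be>0$. All constants, including implied ones, may depend on $\be$ but not
on $n$ or $\ga$. Time is measured on a unit-cost RAM.

\begin{theorem}\label{thm:main}
A randomized algorithm solves NSWR, except with probability $n^{-\be}$, in time
\[
O(\ga^{-2}n\log n)+2^{\ga^{-O(1)}}n .
\]
It queries $O(\ga^{-2}n\log n)+\ga^{-O(1)}n$ pairs.
\end{theorem}

Together with the dislocation bounds of~\cite{BM08}, this settles the problem
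of~\cite{GLLP}, and does so with an exactly optimal order. The next theorem is
the stronger one when $\ga$ decreases quickly with $n$.

\begin{theorem}\label{thm:weak}
A randomized algorithm solves NSWR, except with probability $n^{-\be}$, in time
\[
n\,2^{O(\ga^{-2}+\ga^{-1}\sqrt{\log n})}.
\]
This is polynomial if $\ga=\Omega(1/\sqrt{\log n})$, and it is $n^{1+o(1)}$ if
$\ga\sqrt{\log n}\to\infty$.
\end{theorem}

Both algorithms use the following property of optimal orders. Throughout the
paper,
\[
K=\left\lceil C_0\,(\ga^{-4}+\ga^{-2}\ln n)\right\rceil
\]
for a sufficiently large constant $C_0$.

\begin{theorem}\label{thm:dist}
Fix a set of at most $n$ items. Except with probability $n^{-\be-10}$, each of
its optimal orders $\si$ has the following property. If $A,B$ are sets such that
$x<y$ and $\si(x)>\si(y)$ for all $x\in A$ and $y\in B$, then $|A||B|\le K$. In
particular, $\si$ has maximum dislocation at most $K$.
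\end{theorem}

Our last result addresses optimality.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(i)] If $\ga\ge n^{-1/10}$ and $n$ is large, an algorithm that solves NSWR
with probability at least $1/2$ needs $\Omega(\ga^{-2}n\log n)$ queries in the
worst case.
\item[(ii)] Suppose that $\ga\le1/4$ and that an algorithm solves NSWR in time
$T$ except with probability $n^{-\be}$. Let
$k\le\min\{n,\sqrt{\be\ln n}/(3\ga)\}$. Then an optimal order of a uniformly
random tournament on $k$ vertices can be found in time $O(T+n)$ except with
probability $n^{-\be/4}$.
\end{enumerate}
\end{theorem}

By (i), the first term in Theorem~\ref{thm:main} is optimal. If
$\ga=o(1/\sqrt{\log n})$, then (ii) allows $k=\omega(\log n)$, so a polynomial
algorithm for NSWR would solve uniformly random tournaments in time $2^{o(k)}$.
We know of no such algorithm, and if none exists then the polynomial range in
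Theorem~\ref{thm:weak} is best possible. We have not proved that the second term
in Theorem~\ref{thm:main} can be reduced to $2^{O(\ga^{-2})}n$, which would unify
the two algorithms.

\subsection{Techniques}

As in~\cite{BM08}, we grow a random subset of the items. New items are placed
approximately by the noisy binary search of~\cite{FRPU}, and optimality is then
restored by dynamic programming. As in~\cite{GLLP}, items are inserted in
batches. The dynamic program of~\cite{BM08} is exponential in the maximum
dislocation, which is of order $\log n$. We reduce its cost in two ways.

For Theorem~\ref{thm:main}, the size of the program adapts to the local noise.
In Section~\ref{sec:presorted} we repeatedly halve the error of an approximate
order, and after each halving we run local tests on the observed answers. Passing
the tests guarantees that an optimal order is close to the current one at that
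place. A test at scale $\ell$ fails with probability $e^{-\Omega(\ga^2\ell)}$,
and a failure costs only $e^{\alpha\ga^2\ell}$ states for a small constant
$\alpha$. Hence the average number of states is bounded in terms of $\ga$. The
halving step uses two familiar operations, ranking by wins~\cite{CFR} and moving
a single item to its best position~\cite{KS}.

For Theorem~\ref{thm:weak}, we use Theorem~\ref{thm:dist} to show that each
prefix of an optimal order has only $e^{O(\sqrt K)}$ possibilities. The count
uses the encoding of prefixes by integer partitions due to Fomin and
Pilipczuk~\cite{FP}. Theorem~\ref{thm:dist} is proved in Section~\ref{sec:dist}.
The proof applies an exchange, used in~\cite{BM09} for the Mallows model, to a
largest reversed pair of sets. It bounds the noise by a dyadic decomposition in
the spirit of~\cite{dlV}. Section~\ref{sec:alg} assembles the algorithms, and
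Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\subsection{Distances between rankings}

Let $\si[p]=\{x:\si(x)\le p\}$ for any integer $p$. For two orders of the same
set, let $\kappa(\si,\tau)$ be the maximum of $|A||B|$ over all sets such that
$A$ lies entirely before $B$ in one order and entirely after $B$ in the other.
Theorem~\ref{thm:dist} says that $\kappa(\si,\pi)\le K$. Restricting both orders
to a subset does not increase $\kappa$.

\begin{claim}\label{cl:kappa}
Let $k\ge1$ and $\kappa(\si,\tau)\le k$.
\begin{enumerate}
\item[(a)] $|\si(x)-\tau(x)|\le k$ for all $x$, and
$|\si[p]\setminus\tau[p]|\le\sqrt k$ for all $p$.
\item[(b)] $\si[p]$ belongs to a family of $e^{O(\sqrt k)}$ sets that depends
only on $\tau,p,k$. Their symmetric differences with $\tau[p]$ lie within $k$
positions of $p$ in $\tau$, and can be listed in time $e^{O(\sqrt k)}$.
\end{enumerate}
Moreover, any two orders satisfy
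$\kappa(\si,\tau)\le4\max\{\kappa(\si,\pi),\kappa(\tau,\pi)\}$.
\end{claim}

\begin{proof}
An item that moves $d$ places is reversed with at least $d$ items on one side of
it. The sets $\si[p]\setminus\tau[p]$ and $\tau[p]\setminus\si[p]$ have equal
size and are reversed with each other. This proves (a).

For (b), list the items outside $\si[p]$ in the order $\tau$ as
$x_1,x_2,\dots$. Let $\lambda_i$ count the items of $\si[p]$ that follow $x_i$ in
$\tau$. The sequence $\lambda$ is nonincreasing, it determines $\si[p]$ through
$\tau(x_i)=p+i-\lambda_i$, and $i\lambda_i\le k$. Put $s=\lfloor\sqrt k\rfloor$.
The Young diagram of $\lambda$ is determined by its first $s$ rows and its first
$s$ columns, and by symmetry it suffices to count the rows. Those with index in
$(s2^{-j-1},s2^{-j}]$ form a monotone sequence of at most $s2^{-j}$ numbers, each
at most $s2^{j+3}$. There are at most $(9e\,4^j)^{s2^{-j}}$ such sequences, and
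the product over $j\ge0$ is $e^{O(s)}$. The diagrams can be listed by
backtracking.

Finally, let $A$ precede $B$ in $\tau$ and follow $B$ in $\si$, and let $z\in A$
be a median of $A$ in the true order. If at least half of $B$ is above $z$, then
$\si$ and $\pi$ reverse the sets $\{x\in A:x\le z\}$ and $\{y\in B:y>z\}$.
Otherwise $\tau$ and $\pi$ reverse $\{x\in A:x\ge z\}$ and $\{y\in B:y<z\}$.
\end{proof}

We also need a local distance. For an interval $P$ of integers, let $c_P(t)$ be
the point of $P$ nearest to $t$. For integer-valued functions $f,g$ on the items
put
\[
d_P(f,g)=\max_x|c_P(f(x))-c_P(g(x))|.
\]
This satisfies the triangle inequality and is nondecreasing in $P$. For
$P=\mathbb Z$ it is the maximum distance $\|f-g\|$. If $d_P(f,g)\le d$ and
$[p-d-1,p+d+1]\subseteq P$, then
\begin{equation}\label{eq:local}
f(x)\le p\ \Rightarrow\ g(x)\le p+d,\qquad
f(x)\ge p\ \Rightarrow\ g(x)\ge p-d .
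\end{equation}

\begin{claim}\label{cl:sort}
If $\tau$ sorts the items by the values of $g$, with ties broken arbitrarily,
then $d_P(\tau,\si)\le2d_P(g,\si)$ for every order $\si$.
\end{claim}

\begin{proof}
If $\tau(x)=i$, then $c_P(g(x))$ is the $i$-th smallest value of $c_P\circ g$.
The $i$-th smallest value of $c_P\circ\si$ is $c_P(i)$. These two numbers differ
by at most $d_P(g,\si)$, so $d_P(\tau,g)\le d_P(g,\si)$.
\end{proof}

For a set $G$ of pairs, put $Z(G)=\sum_{\{x,y\}\in G}Z_{xy}$ and
$N(G)=Z(G)-2\ga|G|$. Hoeffding's inequality~\cite{Hoeffding} gives, for fixed
$G,G'$ and $u>0$,
\begin{align}
\P[\,|N(G)-N(G')|\ge u\,]&\le2e^{-u^2/(2|G\triangle G'|)},\label{eq:hoef}\\
\P[\,\ga|G|-Z(G)\ge u\,]&\le e^{-(u+\ga|G|)^2/(2|G|)}\le e^{-2\ga u}.
\label{eq:drift}
\end{align}
An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with
probability at most $n^{-\be-10}$. By the choice of $C_0$, a failure probability
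of $n^{O(1)}e^{-\Omega(\ga^2K)}$ suffices.

\section{Sorting a presorted list in nearly linear time}\label{sec:presorted}

The aim of this section is the following lemma.

\begin{lemma}\label{lem:presort}
There are a number $D=O(\ga^{-2}\log n)+\ga^{-O(1)}$ and a deterministic
algorithm such that, for each fixed set $S$ of $m\le n$ items, the following
holds w.o.p. Given any order $\tau_0$ of $S$ within maximum distance $102K$ of
both $\pi$ and some optimal order, the algorithm returns an optimal order of $S$.
It queries $O(mD)$ pairs and takes time
$O(mD)+2^{\ga^{-O(1)}}(m+n^{2/3})$.
\end{lemma}

We begin with two simple facts, which are also used in later sections.

\begin{claim}\label{cl:exchange}
Let $\si$ be optimal, let $U$ be a set of items that are consecutive in $\si$,
and let $L$ be any set. Put
$F=\{(x,y)\in(U\cap L)\times(U\setminus L):\si(y)<\si(x)\}$. Then
$\sum_{(x,y)\in F}q(y,x)\le0$.
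\end{claim}

\begin{proof}
Move $U\cap L$ ahead of $U\setminus L$, keeping the order within each part. The
score changes by twice the stated sum.
\end{proof}

\begin{claim}\label{cl:path}
Let $\tau_0$ be an order of $S$, and let $\mathcal A$ be a family of sets that
contains all prefixes of some optimal order. Whenever $x\notin A$ and both $A$
and $A\cup\{x\}$ are in $\mathcal A$, join them by an arc of weight
\[
\wt(A,x)=\sum_{y\in A}q(x,y)-\sum_{y:\,\tau_0(y)<\tau_0(x)}q(x,y).
\]
Then a heaviest path from $\emptyset$ to $S$ adds the items in an optimal order.
\end{claim}

\begin{proof}
A path that adds the items in the order $\si$ has weight
$s_q(\si)-s_q(\tau_0)$.
\end{proof}

\subsection{One pass}

Choose a small constant $c\le1/160$, and then a large constant $C$. Set
\[
\eps=c\ga^3,\qquad \theta=\ga^2\eps^2/100 .
\]
Let $r$ be the least power of two exceeding $C(\ga\theta)^{-2}$, and let
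$\ell_0=r^2$. Let $D$ be the least power of two that is at least
$\max\{\ell_0,102K\}$.

The \emph{blocks} of an order are the sets of items in positions $(ir,(i+1)r]$. A
\emph{cell} of length $\ell$ is an integer interval $Q=(i\ell,(i+1)\ell]$ that
meets $[m]$. We write $Q^j$ for $Q$ extended by $j\ell$ on each side. Note that
each half $R$ of $Q$ satisfies $R^{60}\subseteq Q^{30}$.

The algorithm makes one pass for each $\ell=D,D/2,\dots,\ell_0$. A pass receives
an order $\tau$, initially $\tau_0$, and hands an order $\tau''$ to the next
pass.

\paragraph{Step 1.} Consider every two distinct blocks $I,J$ of $\tau$ that
contain items at most $2\ell$ positions apart. Choose an order $\rho_{IJ}$ of
$I\cup J$ that maximizes the contribution of the pairs in $I\times J$ to the
score. Decide a pair $x,y$ by $\rho_{IJ}$ if its items lie in different blocks
$I,J$ and $|\tau(x)-\tau(y)|\le2\ell$. Decide all other pairs by $\tau$. Let
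$g(x)$ be one plus the number of items decided to precede $x$, and let $\tau'$
sort the items by $g$. Since $\|g-\tau\|\le2\ell$, Claim~\ref{cl:sort} gives
$\|\tau'-\tau\|\le4\ell$.

\paragraph{Step 2.} For each item $x$, consider the function
\[
f_x(p)=\sum_{y\in\tau'[p]}q(x,y)\qquad\text{on}\qquad
R_x=\{p\in[m]:|p-\tau'(x)|\le5\ell\}.
\]
Let $g'(x)\in R_x$ maximize $f_x$, and let $\tau''$ sort the items by $g'$. Then
$\|\tau''-\tau'\|\le10\ell$.

\paragraph{Step 3.} For blocks $I,J$ of $\tau'$ with $I$ before $J$, define
\[
\Delta(I,J)=\max_\rho\sum_{x\in I,\ y\in J:\ \rho(y)<\rho(x)}(\ga-q(y,x))\ \ge0,
\]
where $\rho$ ranges over the orders of $I\cup J$. Let $\Delta(Q)$ be the sum of
$\Delta(I,J)$ over all such blocks with positions in $Q^{50}$. A cell $Q$ of
length $\ell$ \emph{passes} if both of the following hold.
\begin{enumerate}
\item[(T1)] $\Delta(Q)\le\ga\eps^2\ell^2/4$.
\item[(T2)] If $\tau'(x)\in Q^{35}$, $p\in R_x$ and
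$f_x(p)\ge f_x(g'(x))-4\eps\ell$, then $|p-g'(x)|\le\ell/4$.
\end{enumerate}

Both $\rho_{IJ}$ and $\Delta(I,J)$ depend only on a sign matrix of size at most
$r\times r$. We tabulate them once in a binary trie, in time
$2^{O(r^2)}=2^{\ga^{-O(1)}}$. A lookup then takes time proportional to the size
of the matrix. Only differences of values of $f_x$ are needed, and these take
time $O(\ell)$ per item. So a pass takes time $O(m\ell)$, and all passes together
take time $O(mD)$. Every order produced is within maximum distance $28D$ of
$\tau_0$.

The next claim will be applied both to an optimal order and to the true order.
Write $f^\si_x(p)=\sum_{y\in\si[p]}q(x,y)$.

\begin{claim}\label{cl:pass}
Let $Q$ be a cell of length $\ell$, and let $\si$ be any order with
$d_{Q^{60}}(\si,\tau)\le\ell$.
\begin{enumerate}
\item[(a)] $d_{Q^{60}}(\si,\tau')\le5\ell$. Hence
$\tau'[p-5\ell]\subseteq\si[p]\subseteq\tau'[p+5\ell]$ for $p\in Q^{50}$, and
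$|\si(x)-\tau'(x)|\le5\ell$ whenever $\tau'(x)\in Q^{50}$.
\item[(b)] If $|\si[p]\setminus\tau'[p]|\le\eps\ell$, then
$|f_x(p)-f^\si_x(p)|\le2\eps\ell$.
\item[(c)] If $|g'(x)-\si(x)|\le\ell/4$ whenever $\tau'(x)\in Q^{35}$, then
$d_{Q^{30}}(\si,\tau'')\le\ell/2$.
\end{enumerate}
\end{claim}

\begin{proof}
Part (a) follows from $\|\tau'-\tau\|\le4\ell$ and~\eqref{eq:local}, and (b) is
immediate. For (c), suppose that $\tau'(x)$ lies to the left of $Q^{35}$. Then
$g'(x)$ lies to the left of $Q^{30}$, and by~\eqref{eq:local} so does $\si(x)$.
The same holds on the right. Thus $d_{Q^{30}}(g',\si)\le\ell/4$, and
Claim~\ref{cl:sort} applies.
\end{proof}

\subsection{What the tests certify}

\begin{lemma}\label{lem:sound}
Suppose that $\si$ is optimal, $d_{Q^{60}}(\si,\tau)\le\ell$, and $Q$ passes.
Then $|\si[p]\setminus\tau'[p]|\le\eps\ell$ for all $p\in Q^{40}$, and
$d_{Q^{30}}(\si,\tau'')\le\ell/2$.
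\end{lemma}

\begin{proof}
Put $h(p)=|\si[p]\setminus\tau'[p]|$. First let $p\in Q^{40}$ be a multiple of
$r$, and take the set $F$ of Claim~\ref{cl:exchange} with $U=S$ and $L=\tau'[p]$.
If $(x,y)\in F$, then by Claim~\ref{cl:pass}(a) and~\eqref{eq:local},
\[
p-5\ell<\si(y)<\si(x)\le p+5\ell,\qquad\text{so}\qquad
p-10\ell<\tau'(x)\le p<\tau'(y)\le p+10\ell .
\]
Hence $F$ involves only blocks with positions in $Q^{50}$. Each block lies inside
$L$ or outside $L$. So $F\cap(I\times J)$ is either empty or the set of pairs in
the definition of $\Delta(I,J)$ with $\rho$ induced by $\si$. Therefore
\[
\ga|F|\le\sum_{(x,y)\in F}(\ga-q(y,x))\le\Delta(Q)\le\ga\eps^2\ell^2/4 .
\]
Since $F$ contains $(L\setminus\si[p])\times(\si[p]\setminus L)$, we get
$h(p)\le\eps\ell/2$. The function $h$ changes by at most one at each step and
$r\le\eps\ell/2$. So $h(p)\le\eps\ell$ on all of $Q^{40}$.

Now let $\tau'(x)\in Q^{35}$, so that $\si(x)\in R_x\subseteq Q^{40}$. Moving $x$
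to just after $\si[p]\setminus\{x\}$ changes the score of $\si$ by
$2(f^\si_x(p)-f^\si_x(\si(x)))$. Hence $\si(x)$ maximizes $f^\si_x$. By
Claim~\ref{cl:pass}(b), $f_x(\si(x))\ge f_x(g'(x))-4\eps\ell$. Test (T2) gives
$|\si(x)-g'(x)|\le\ell/4$, and Claim~\ref{cl:pass}(c) finishes the proof.
\end{proof}

\subsection{The tests rarely fail}

For the analysis we name the items by their true ranks, so that $S=[m]$ and $\pi$
is the identity. The orders $\tau$ and $\tau'$ depend on the noise. We deal with
this by defining an event that covers all possible blocks at once.

A \emph{patchwork} is a family of disjoint sets of at most $r$ items, together
with an order of $I\cup J$ for every two distinct sets $I,J$ of the family. Its
\emph{error set} consists of the pairs, with one item in $I$ and one in $J$, that
the corresponding order places incorrectly. Let $Q$ be a cell of length $\ell$
and let $T=Q^{60}\cap[m]$, regarded as a set of items. Call $Q$ \emph{quiet} if
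both of the following hold.
\begin{enumerate}
\item[(Q1)] Every patchwork of at most $121\ell/r$ subsets of $T$ has an error
set $G$ satisfying $\ga|G|-Z(G)\le\theta\ell^2$.
\item[(Q2)] For every $x\in T$ and every interval $Y\subseteq T\setminus\{x\}$,
we have $\sum_{y\in Y}Z_{xy}\ge\ga|Y|-\ga\ell/20$.
\end{enumerate}
This event depends only on the signs $Z_{xy}$ with $x,y\in T$.

\begin{lemma}\label{lem:quiet}
A cell of length $\ell\ge\ell_0$ is quiet with probability at least
$1-e^{-\ga^2\ell/20}$.
\end{lemma}

\begin{proof}
The number of patchworks in (Q1) is at most
$(122\ell)^{121\ell}\,((2r)!)^{(121\ell/r)^2}$. This is at most
$e^{\ga\theta\ell^2}$ because $\ell\ge r\ge C(\ga\theta)^{-2}$.
By~\eqref{eq:drift}, (Q1) fails with probability at most
$e^{-\ga\theta\ell^2}\le e^{-\ell}$, and (Q2) fails with probability at most
$(121\ell)^3e^{-\ga^2\ell/10}$. The sum is at most $e^{-\ga^2\ell/20}$ for
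$\ell\ge\ell_0$.
\end{proof}

\begin{lemma}\label{lem:complete}
If $Q$ is quiet and $d_{Q^{60}}(\pi,\tau)\le\ell$, then $Q$ passes and
$d_{Q^{30}}(\pi,\tau'')\le\ell/2$.
\end{lemma}

\begin{proof}
Let $W=\{x:\tau'(x)\in Q^{50}\}$. By Claim~\ref{cl:pass}(a), $W\subseteq T$. Let
$M$ be the number of pairs in $W$ that $\tau'$ orders incorrectly. We first bound
$M$.

The blocks of $\tau$ with positions in $Q^{56}$ consist of items of $T$. They
form a patchwork with the orders $\rho_{IJ}$ of Step~1, where we use the true
order for pairs of blocks that Step~1 did not consider. Let $G$ be its error set.
Each $\rho_{IJ}$ scores at least as well on $I\times J$ as the true order. So
$Z(G)\le0$, and (Q1) gives $|G|\le\theta\ell^2/\ga$.

Let $x\in W$. Then $\tau(x)\in Q^{54}$. By~\eqref{eq:local}, $\tau$ correctly
orders $x$ and every $y$ with $|\tau(x)-\tau(y)|>2\ell$. Hence each pair at $x$
that Step~1 decides incorrectly belongs to $G$ or lies inside a block. Writing
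$\err(x)=|g(x)-x|$, we obtain
\[
\sum_{x\in W}\err(x)\le2|G|+101\ell r\le3\theta\ell^2/\ga .
\]
If $\tau'$ orders $x,y$ incorrectly, then $|x-y|\le\err(x)+\err(y)$. Charge such
a pair to the item with the larger value of $\err$. An item $x$ is charged at
most $4\err(x)$ times, so
\[
M\le12\theta\ell^2/\ga\le\eps^2\ell^2 .
\]

To check (T1), take the patchwork formed by the blocks of $\tau'$ in $W$ and the
orders that attain the maxima $\Delta(I,J)$. Let $G'$ be its error set, and let
$F$ be the set of pairs that appear in the sum $\Delta(Q)$. Then
$|F\triangle G'|\le M$. A pair in $F\cap G'$ is correctly ordered by $\tau'$, so
it contributes at most $\ga-Z_{xy}$. All terms have absolute value at most $2$.
Thus (Q1) gives
\[
\Delta(Q)\le\ga|G'|-Z(G')+2M\le25\theta\ell^2/\ga=\ga\eps^2\ell^2/4 .
\]

To check (T2), first let $p\in Q^{40}$. The sets $\pi[p]\setminus\tau'[p]$ and
$\tau'[p]\setminus\pi[p]$ lie in $W$, and every pair between them is ordered
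incorrectly. So each has at most $\sqrt M\le\eps\ell$ items. Now let
$\tau'(x)\in Q^{35}$, so that $x\in R_x\subseteq Q^{40}$. Suppose that $p\in R_x$
and $f_x(p)\ge f_x(g'(x))-4\eps\ell$. Then $f_x(p)\ge f_x(x)-4\eps\ell$, and
Claim~\ref{cl:pass}(b) and (Q2) give
\[
8\eps\ell\ \ge\ f^\pi_x(x)-f^\pi_x(p)\ \ge\ \ga(|p-x|-1)-\ga\ell/20 .
\]
Since $\eps\le\ga/160$ and $\ell\ge40$, it follows that $|p-x|\le\ell/8$. This
applies in particular to $p=g'(x)$. So (T2) holds, and Claim~\ref{cl:pass}(c)
gives the remaining assertion.
\end{proof}

\subsection{The dynamic program}

\begin{proof}[Proof of Lemma~\ref{lem:presort}]
Run all the passes. Call a cell \emph{certified} if it passes and so does every
larger cell containing it. By Lemma~\ref{lem:quiet}, w.o.p.\ all cells of length
$D$ are quiet, and then they pass by Lemma~\ref{lem:complete}. If one of them
does not pass, the algorithm stops. Otherwise let $\ell(p)$ be the length of the
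smallest certified cell that contains the position $p$.

\emph{The states.} Let $\ell=\ell(p)$ and let $\tau'$ come from the pass at scale
$\ell$. The states at position $p$ are the sets $A$ with
\begin{equation}\label{eq:states}
|A|=p,\qquad \tau'[p-5\ell]\subseteq A\subseteq\tau'[p+5\ell],\qquad
|A\setminus\tau'[p]|\le\eps\ell .
\end{equation}
Let $\si$ be an optimal order with $\|\si-\tau_0\|\le D$. Apply
Lemma~\ref{lem:sound} successively to the certified cells that contain $p$,
starting with the largest. Together with Claim~\ref{cl:pass}(a), it shows that
$\si[p]$ satisfies~\eqref{eq:states}. So Claim~\ref{cl:path} produces an optimal
order.

\emph{The cost of a position.} There are at most $(5e/\eps)^{2\eps\ell}$ states
at $p$. The positions split into runs on which $\ell(p)=\ell$ is constant, each
run being the part in $[m]$ of a cell of length $\ell_0$ or $\ell/2$. For a run
$(u,v]$ we also use~\eqref{eq:states} at $p=u$, as Lemma~\ref{lem:sound} permits.
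The states of the run agree outside a window of $O(\ell)$ items, and we store
them as bit strings on this window. Because $\|\tau'-\tau_0\|=O(D)$, the number
$\wt(\tau'[u],x)$ can be computed in time $O(D)$ for each item $x$ of the window.
After that, any arc weight in the run takes time $O(\ell)$.

Where runs of scales $\ell$ and $\bar\ell$ meet at $u$, we compute in time $O(D)$
the symmetric difference of their two sets $\tau'[u]$. It has $O(\ell+\bar\ell)$
items, since both sets are close to $\si[u]$. Each state can then be translated
from one encoding to the other in time $(\ell+\bar\ell)^{O(1)}$, and we charge
this to the run of larger scale.

Only pairs at distance $O(D)$ in $\tau_0$ are ever queried. Apart from a total of
$O(mD)$, the time spent at a position of scale $\ell$ is
\[
\ell^{O(1)}(5e/\eps)^{2\eps\ell}\le e^{\alpha\ga^2\ell},
\qquad\text{where }\alpha=O(c^{2/3}).
\]
Here we used $\eps\ln(5e/\eps)=O(\eps^{2/3})$, and $\ell^{O(1)}\le e^{\eps\ell}$
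for $\ell\ge\ell_0$. The number $K$ does not depend on $c$. So we can choose $c$
small enough that $\alpha\le1/100$ and
$e^{\alpha\ga^2D}\le2^{\ga^{-O(1)}}n^{1/2}$.

\emph{The total cost.} By Lemma~\ref{lem:complete} and induction, a cell is
certified if it and all larger cells containing it are quiet. Hence $\ell(p)$ is
at most twice the length of the largest non-quiet cell containing $p$, and equals
$\ell_0$ if there is no such cell.

Let $\nu_\ell$ be the number of non-quiet cells of length $\ell$. Cells whose
indices are congruent modulo $121$ are quiet independently. A sum of independent
indicators with mean $\mu$ exceeds $2\mu+t$ with probability at most $e^{-t}$.
There are $O(\log n)$ scales, so w.o.p.\ all of them satisfy
\[
\nu_\ell\le2\lceil m/\ell\rceil e^{-\ga^2\ell/20}+O(\log n).
\]
The time spent at all positions is then at most
\[
m\,e^{\alpha\ga^2\ell_0}+\sum_{\ell_0\le\ell<D}\ell\,\nu_\ell\,e^{2\alpha\ga^2\ell}
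\le2^{\ga^{-O(1)}}m+O\!\left(D\log n\cdot e^{\alpha\ga^2D}\right)
\le2^{\ga^{-O(1)}}(m+n^{2/3}),
\]
where the sum is over powers of two. All the events used depend only on $Z$, so
the conclusion holds for all admissible inputs $\tau_0$ at once.
\end{proof}

\section{The discrepancy between optimal orders and the true order}
\label{sec:dist}

We now prove Theorem~\ref{thm:dist}. Name the $m\le n$ items by their true ranks.
Fix an integer $k>K$ and put $s=\sqrt k$. We show that the probability that some
optimal order has $\kappa(\si,\pi)=k$ is $O(n^4e^{-\ga^2k/2048})$. Summing over
$K<k\le n^2$ then proves the theorem, and the dislocation bound follows from
Claim~\ref{cl:kappa}(a).

\subsection{An exchange at one scale}

Let $\si$ be any order with $\kappa(\si,\pi)=k$. Choose reversed sets $A,B$, with
$A$ below $B$ in the true order, of sizes $a,b$ with $ab=k$. The model is
invariant under reversing all orders and negating $q$. At the cost of a factor
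two in probability we may therefore assume $a\le s\le b$.

Let $t=\max A$ and $L=[t]$. List the items of $L$ from last to first in $\si$ as
$x_1,x_2,\dots$. List the other items from first to last as $y_1,y_2,\dots$. Then
$y_b$ precedes $x_a$ in $\si$. Moreover, by the maximality of $k$,
\begin{equation}\label{eq:hyp}
\si(y_j)<\si(x_i)\quad\Longrightarrow\quad ij\le k .
\end{equation}
Let $U=\si[v]\setminus\si[u]$ be the segment of $\si$ from $y_{\lceil b/2\rceil}$
to $x_{\lceil a/2\rceil}$, inclusive. Put
\[
A'=U\cap L,\qquad B'=U\setminus L,\qquad
F=\{(x,y)\in A'\times B':\si(y)<\si(x)\}.
\]
By~\eqref{eq:hyp}, $|A'|\le2a$ and $|B'|\le2b$, so $|U|\le4b$. The set $F$
contains all pairs $(x_i,y_j)$ with $\lceil a/2\rceil\le i\le a$ and
$\lceil b/2\rceil\le j\le b$, so $|F|\ge k/4$. If $\si$ is optimal, then
Claim~\ref{cl:exchange} gives $Z(F)\le0$, and therefore
\begin{equation}\label{eq:bad}
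N(F)\le-\ga k/2 .
\end{equation}

\subsection{Bounding the noise}

There are $O(n^4)$ choices of $(a,t,u,v)$, so the following lemma completes the
proof of Theorem~\ref{thm:dist}.

\begin{lemma}
Fix $a,t,u,v$. Except with probability $O(e^{-\ga^2k/2048})$, no set $F$ that
arises as above with these parameters, from any order with
$\kappa(\si,\pi)=k$, satisfies~\eqref{eq:bad}.
\end{lemma}

\begin{proof}
Choose $J$ with $s/2<2^J\le s$. For $0\le j\le J$, let $h_j(x)$ be the largest
multiple of $2^j$ that is smaller than $\si(x)$. Define
\[
F_j=\{(x,y)\in A'\times B':\si(y)\le h_j(x)\},\qquad
F_*=\{(x,y)\in A'\times B':y\le h_J(x)\}.
\]
Then $F=F_0\supseteq F_1\supseteq\dots\supseteq F_J$. We have
\[
|F_*|\le4k,\qquad |F_J\triangle F_*|\le4as,\qquad
|F_{J-i}\setminus F_{J-i+1}|\le2as\,2^{-i}\quad(1\le i\le J).
\]
The second bound holds because, by Claim~\ref{cl:kappa}(a), every prefix of $\si$
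differs from the true prefix of the same size in at most $2s$ items.

Next we count the possibilities. By Claim~\ref{cl:kappa}(b), each prefix of $\si$
has $e^{O(s)}$ possibilities, and hence so does $(A',B')$. On $U$, the function
$h_J$ takes values in a fixed set of size at most $4b/2^J+2\le10b/s=10s/a$. Its
restriction to $A'$ thus has at most $(10s/a)^{2a}=e^{O(s)}$ possibilities. So
there are $e^{O(s)}$ possible sets $F_*$.

The restriction of $h_J$ to all of $U$ is determined by $O(b/s)$ prefixes, so it
has $e^{O(b)}$ possibilities. The restriction of $h_{J-i}$ needs only $i$ more
bits per item. It determines $F_{J-i}$ and $F_{J-i+1}$, because
$\si(y)\le h_j(x)$ is equivalent to $h_j(y)<h_j(x)$. So there are $e^{O(b)}$
possible pairs $(F_J,F_*)$ and $e^{O(bi)}$ possible pairs
$(F_{J-i},F_{J-i+1})$.

Apply~\eqref{eq:hoef} and a union bound, noting that $k^2/(as)=sb$. The
inequalities on the left below hold for all the possible sets, except with the
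probabilities on the right.
\begin{align*}
|N(F_*)|&<\ga k/8,
 &&2\exp\big(O(s)-\ga^2s^2/512\big),\\
|N(F_J)-N(F_*)|&<\ga k/8,
 &&2\exp\big(O(b)-\ga^2sb/512\big),\\
|N(F_{J-i})-N(F_{J-i+1})|&<(3/4)^i\,\ga k/16,
 &&2\exp\big(O(bi)-(9/8)^i\ga^2sb/1024\big).
\end{align*}
We have $\ga^2s\ge\sqrt{C_0}$ and $sb\ge k$. For large $C_0$ these probabilities,
summed also over $i$, total $O(e^{-\ga^2k/2048})$. When all the inequalities
hold, $|N(F)|<(\frac18+\frac18+\frac3{16})\ga k<\ga k/2$.
\end{proof}

\section{The algorithms}\label{sec:alg}

Both algorithms shuffle the items and let $S_j$ be the set of the first $m_j$ of
them, where $1=m_0<m_1<\dots$ and the last term is $n$. Round $j$ turns an
optimal order $\si_j$ of $S_j$ into an optimal order of $S_{j+1}$. In this round
the items of $S_j$ are \emph{old}, those of $S_{j+1}\setminus S_j$ are
\emph{new}, and $\rk(x)=|\{y\in S_j:y\le x\}|$.

The sets $S_j$ are independent of the noise, so Theorem~\ref{thm:dist} and
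Lemma~\ref{lem:presort} apply to each of them. Each analysis below uses at most
$10n$ events that hold w.o.p., which gives total failure probability at most
$n^{-\be}$. An algorithm that exceeds its time or query bound is stopped.

\begin{lemma}\label{lem:search}
Given an order $\si_j$ of $S_j$ with $\kappa(\si_j,\pi)\le K$ and a new item $x$,
one can compute in time $O(\ga^{-2}\log n)$ an integer $\hat p(x)$ that w.o.p.\
satisfies $|\hat p(x)-\rk(x)|\le12K$. The order $\si_j$ may depend on $q$.
\end{lemma}

\begin{proof}
By~\eqref{eq:drift}, w.o.p.\ every set $Y$ of $4K$ items that are consecutive in
the true order of $S_j$ satisfies $\sum_{y\in Y}Z_{xy}\ge3\ga K$. Cut $\si_j$
into segments of $4K$ positions, ignoring a remainder. Call a segment $(u,u+4K]$
\emph{low} if $u+4K\le\rk(x)$, and \emph{high} if $u\ge\rk(x)$. At most one
segment is neither.

By Claim~\ref{cl:kappa}(a), the items of a segment differ from those with the
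corresponding true ranks in at most $4\sqrt K\le\ga K$ items. So the average of
$q(x,y)$ is at least $\ga/2$ over a low segment, and at most $-\ga/2$ over a high
one. A majority vote over $O(\ga^{-2})$ items, drawn from the segment with
replacement, therefore tells low from high with error probability at most $0.01$.
Given $q$, repeated votes are independent.

Split the segments into three classes by their index modulo $3$. In at least two
classes every segment is low or high. For such a class, let $i^*$ be the number
of low segments. Then $|12Ki^*-\rk(x)|\le12K$. We search for $i^*$ in all three
classes and return $12K$ times the median result.

For the search we use the walk of~\cite{FRPU}. Take a balanced binary search tree
on the possible values of $i^*$, and extend each leaf by a path of length
$t=C'\log n$, where $C'$ is a large constant. Start at the root. At each node,
use two votes to test whether $i^*$ lies in its interval. If the test fails, move
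to the parent. Otherwise move to a child, chosen by a third vote if there are two
children. Each step moves toward the end of the correct path with conditional
probability at least $0.97$. So w.o.p.\ at least $0.9t$ of the first $t$ steps do
so, and the walk is then on the correct path.
\end{proof}

For an old item put $\hat p(y)=\si_j(y)$. By Theorem~\ref{thm:dist} and
Lemma~\ref{lem:search}, we may assume that $|\hat p(x)-\rk(x)|\le12K$ for all
$x\in S_{j+1}$. Let $\tau_0$ sort $S_{j+1}$ by $\hat p$, using counting sort.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $m_j=\min\{2^j,n\}$. Given $S_{j+1}$, the old items form a uniformly random
subset of density at least $1/2$. By Hoeffding's inequality for sampling without
replacement, w.o.p.\ every $101K$ consecutive items in the true order of
$S_{j+1}$ include more than $25K$ old ones.

If $\tau_0$ orders $x,y$ incorrectly, then $|\rk(x)-\rk(y)|\le24K$. The true
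interval from $x$ to $y$ thus contains at most $25K$ old items, and so it has
fewer than $101K$ items in all. Hence $\|\tau_0-\pi\|\le101K$. By
Theorem~\ref{thm:dist}, $\tau_0$ is within $102K$ of every optimal order of
$S_{j+1}$, and Lemma~\ref{lem:presort} finds an optimal order.

There are $O(\log n)$ rounds and $\sum_jm_j=O(n)$. So the total time is
$O(nD)+2^{\ga^{-O(1)}}n$, and $O(nD)$ pairs are queried.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Put $h=\lceil\sqrt K\rceil$ and $\eta=e^{-h}/(104K)$. Take
$m_{j+1}=\min\{n,\,m_j+\lceil\eta m_j\rceil\}$. Then
$\sum_jm_j=O(n/\eta)=ne^{O(\sqrt K)}$, so it suffices to perform round $j$ in
time $m_je^{O(\sqrt K)}$.

We first show that, w.o.p., for every $p$ at most $h$ new items satisfy
$|\rk(x)-p|\le25K$. This is clear if there is only one new item. Otherwise the
new items form a uniformly random subset of $S_{j+1}$ of density at most $2\eta$.
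A violation gives $h+1$ new items in a true interval of $S_{j+1}$ of length at
most $50K+h+1\le52K$. The probability of this is at most
\[
n\binom{52K}{h}(2\eta)^h\le ne^{-h^2}\le ne^{-K}.
\]
Consequently, for every $p$ at most $h$ new items satisfy
$|\hat p(x)-p|\le13K$.

Let $\si$ be an optimal order of $S_{j+1}$, let $A$ be a prefix of $\si$, and put
$p=|A\cap S_j|$. By Theorem~\ref{thm:dist} and Claim~\ref{cl:kappa}, the
restriction of $\si$ to $S_j$ is at $\kappa$-distance at most $4K$ from $\si_j$.
So $A\cap S_j$ belongs to an explicit family of $e^{O(\sqrt K)}$ sets.

Now let $x$ be a new item. If $x\notin A$, then at least $p-\rk(x)$ larger items
precede it in $\si$, so $\rk(x)\ge p-K$ and $\hat p(x)\ge p-13K$. In the same
way, $x\in A$ implies $\hat p(x)\le p+13K$. Thus, given $p$, the membership in
$A$ of all but $h$ new items is known.

We have found $e^{O(\sqrt K)}$ candidates for $A$ for each $p$. Each candidate
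contains all items with $\hat p<p-13K$ and none with $\hat p>p+13K$, and only
$O(K)$ items lie in between. A candidate is therefore described by $p$ and $O(K)$
bits. It has $O(K)$ outgoing arcs in the graph of Claim~\ref{cl:path}, and each
arc weight involves $O(K)$ answers. A heaviest path can be found in time
$m_je^{O(\sqrt K)}$.
\end{proof}

\section{Query complexity and the range of $\ga$}\label{sec:lower}

Part (i) of Theorem~\ref{thm:lower} follows from Theorem~\ref{thm:dist} by a
standard information-theoretic argument; compare~\cite{MWR,GX}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Let $\pi$ be uniformly random, and let each answer be correct with probability
exactly $1/2+\ga$, independently. For large $n$ we have $K\le\sqrt n$. By
Theorem~\ref{thm:dist}, the output is within maximum distance $K$ of $\pi$ with
probability at least $1/3$. At most $(2K+1)^n$ orders lie within this distance of
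a given order. By Fano's inequality, the mutual information between $\pi$ and the
output is at least
\[
\frac13\log_2\frac{n!}{(2K+1)^n}-1=\Omega(n\log n).
\]
A repeated query gives no information. A new query gives at most
$1-H(1/2+\ga)\le4\ga^2$ bits, where $H$ is the binary entropy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Given a tournament on $k$ vertices, add $n-k$ items above them, and answer every
query that involves an added item according to a fixed order of all $n$ items.
Run the algorithm and restrict its output to the $k$ vertices. An optimal order
of the padded instance restricts to an optimal order of the tournament, because
the added items can be placed without any upsets.

Let $E$ be the event that the algorithm fails. Let $\P_0$ be the law under which
the tournament is uniformly random. Let $\P_\ga$ be the law under which each of
its edges agrees with the fixed order independently with probability $1/2+\ga$.
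Under $\P_\ga$ the padded instance has bias $\ga$, so $\P_\ga[E]\le n^{-\be}$. By
the Cauchy--Schwarz inequality,
\[
\P_0[E]^2\le\P_\ga[E]\cdot\mathrm E_\ga\!\left[
\left(\frac{d\P_0}{d\P_\ga}\right)^{2}\right]
\le n^{-\be}(1-4\ga^2)^{-\binom k2}
\le n^{-\be}e^{4\ga^2k^2}\le n^{-5\be/9}.
\]
Hence $\P_0[E]\le n^{-\be/4}$.
\end{proof}

\end{document}
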